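\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{thrm}{Theorem}
\renewcommand{\thethrm}{\Alph{thrm}}
\theoremstyle{definition}
\newtheorem{Def}[subsubsection]{Definition}
\newtheorem{example}[subsubsection]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\bT}{\mathbb T}
\newcommand{\g}{\mathfrak g}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\M}{\mathfrak M}
\newcommand{\Mr}{\mathfrak M_0^{\mathrm{reg}}}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fY}{\mathfrak Y}
\newcommand{\bM}{\mathbf M}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bd}{\mathbf d}
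\newcommand{\wm}{\mathbf w^{\min}}
\newcommand{\rP}{\mathrm P}
\newcommand{\rF}{\mathrm F}
\newcommand{\rH}{\mathrm H}
\newcommand{\X}{\mathcal X}
\newcommand{\cG}{\mathcal G}
\newcommand{\K}{\mathscr K}
\newcommand{\R}{\mathscr R}
\newcommand{\Y}{\mathscr Y}
\newcommand{\Spr}{\mathrm{Spr}}
\newcommand{\IC}{\mathrm{IC}}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\gr}{gr}

\title[Singular $\sigma$-quiver varieties and twisted Yangians]
{Singular $\sigma$-quiver varieties and twisted Yangians of all simply-laced symmetric pairs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Li used smooth fixed-point loci of Nakajima varieties to construct geometric
$\K$-matrices and twisted Yangians for quasi-split symmetric pairs.
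We obtain both for every symmetric pair $(\g,\fk)$ with $\g$ simple of type ADE,
with no hypothesis on polarizations, from perverse sheaves on singular fixed-point loci.
The resulting coideal subalgebra of the Maulik--Okounkov Yangian is shown to be a flat
deformation of the enveloping algebra of the twisted current algebra.
The first-order term of the $\K$-matrix gives a homomorphism from $U(\fk)$ to the top
Borel--Moore homology of a Steinberg-type variety.
\end{abstract}

\maketitle

\section{Introduction}

Let $\g$ be a simple Lie algebra of type ADE, and let $\theta$ be an automorphism with
$\theta^2=1$ and eigenspace decomposition $\g=\fk\oplus\fp$.
Maulik and Okounkov~\cite{MO} built a Yangian $\Y$ from $\R$-matrices acting on the equivariant
cohomology of the Nakajima varieties $\M(\bw)$. It quantizes $\tilde\g[u]$, where $\tilde\g$ is the
sum of $\g$ and a center. The algebra that belongs to the pair $(\g,\fk)$ is a twisted Yangian,
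that is, a coideal subalgebra quantizing the fixed points $\tilde\g[u]^\theta$ of
$xu^k\mapsto\theta(x)(-u)^k$. For the algebraic theory see \cite{M07,BR17,Lu26,UK}.

Li~\cite{Li19} proposed that the geometry behind $(\g,\fk)$ is the fixed-point locus of a symplectic
involution $\sigma$ of $\M(\bw)$. From stable envelopes on these $\sigma$-quiver varieties he obtained a
$\K$-matrix, a subalgebra $\Y_\sigma\subset\Y$, and a $(\Y,\Y_\sigma)$-action on the cohomology of
$\M(\bw)$ \cite[Theorem 5.6.2]{Li19}. The varieties used there are smooth, and the pairs they reach are the
quasi-split ones, whose Satake diagrams have no black vertex.
Nakajima~\cite{N25} showed that the construction needs a compatibility condition on polarizations, which
can fail, and he identified $\Y_\sigma$ in type A. He also posed the problem of treating singular
$\sigma$-quiver varieties, in order to reach more symmetric pairs.

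Our main result covers all Satake diagrams of type ADE. The new cases include AII, AIII and DI of
arbitrary signature, DIII, EIII, EIV, EVI, EVII and EIX. We work on Li's affine $\sigma$-quiver variety
$\fS_0(\bw)=\M_0(\bw)^\sigma$, where $\sigma$ is composed of a diagram involution $a$ and a transpose.
On it we construct a semisimple perverse sheaf $\rP(\bw)$.

\begin{thrm}[Propositions \ref{RE} and \ref{minimal}, Theorem \ref{main}]\label{A}
For every symmetric pair $(\g,\fk)$ with $\g$ simple of type ADE, one can choose $\sigma$, the sheaves $\rP$
and a framing $\wm$ so that the following hold.
\begin{enumerate}
\item The two hyperbolic restrictions of $\rP(\wm+\bw+a\bw)$ define a $\K$-matrix on the localized
equivariant cohomology of $\M(\bw)$, and it satisfies the reflection equation.
\item The associated algebra $\Y_\sigma$ is a coideal subalgebra of $\Y$, and
$\gr\Y_\sigma=U(\tilde\g[u]^\theta)$.
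\item $\Y_\sigma$ acts on the localized equivariant cohomology of these sheaves by convolution operators.
It is the largest subalgebra of $\Y$ whose action there is independent of the chamber.
\end{enumerate}
\end{thrm}

Li also conjectured that, for a quasi-split pair, $U(\fk)$ maps to the top homology of the Steinberg variety
of a smooth $\sigma$-quiver variety \cite[Conjecture 5.3.4]{Li19}. For type AIII see \cite{Li21,X22,SY26}.
The main step toward Theorem~\ref{A} is the corresponding statement for $\rP(\bw)$, for all pairs.

\begin{thrm}[Theorem \ref{action}, Proposition \ref{painting}]\label{B}
For every symmetric pair $(\g,\fk)$ as above and every admissible $\bw$, there is an algebra homomorphism
\[
\varphi_\bw: U(\fk)\longrightarrow \End\rP(\bw)=e\,\rH_{top}(\fY(\bw))\,e,
\]
where $\fY(\bw)$ is a Steinberg-type variety and $e$ is an explicit idempotent. Hyperbolic restriction
corresponds to the coproduct $U(\fk)\to U(\fk)\otimes U(\g)$, and $\bigcap_\bw\ker\varphi_\bw=0$.
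\end{thrm}

We do not determine the image of an individual $\varphi_\bw$. For quasi-split pairs we do not compare
$\rP(\bw)$ with the direct image from Li's smooth varieties, so Theorem~\ref{B} is an analogue of his
conjecture and not its literal statement.

Orthogonal and symplectic gauge groups have no generic stability condition. To define $\rP(\bw)$ we add the
cotangent bundle of the flag variety of the gauge group, which supplies one, and take a sign component of the
resulting Springer action. This device goes back to Hausel, Letellier and Rodriguez-Villegas~\cite{HLRV};
see also \cite{MN}. We expect $\rP(\bw)$ to be a BPS sheaf in the sense of \cite{BDIKP,H24}, but do not use this.
The orthosymplectic quiver stacks themselves are studied through Hall algebras in \cite{DL25}.
The use of a deformation to control hyperbolic restriction follows \cite{N16,Li19}, and the extraction of a
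Lie algebra from a first-order term follows \cite{MO}.

\section{Nakajima varieties and $\sigma$-quiver varieties}

\subsection{Nakajima varieties}
Let $\Gamma$ be the Dynkin graph of $\g$, with vertex set $I$, arrow set $H$, Cartan matrix $(c_{ij})$ and
orientation function $\varepsilon$. Identify the Cartan subalgebra $\fh$ with its dual so that
$(\alpha_i,\alpha_i)=2$. Let $\rho=\sum\varpi_i$, and let $\Omega=\sum x_k\otimes x^k$ be the Casimir tensor.
We regard dimension vectors as weights: $\bv=\sum\bv_i\alpha_i$ and $\bw=\sum\bw_i\varpi_i$.

As in \cite[\S2]{Li19}, $\bM(V,W)$ is the symplectic vector space of triples $(x_h,p_i,q_i)$, with gauge group
$G_V$ and moment map $\mu$. Fix a stability parameter $\xi$ with all $\xi_i>0$. We have projective maps
$\pi:\M(\bv,\bw)\to\M_0(\bw)=\bigsqcup_{\bv'}\Mr(\bv',\bw)$. Set
\[
\rF_\bv(\bw)=\pi_*\C_{\M(\bv,\bw)}[\dim],\qquad \rF(\bw)=\bigoplus_\bv\rF_\bv(\bw).
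\]
The group $\C^\times_\hbar$ scales $\bM(V,W)$, and $\hbar$ is the weight of the symplectic form.
Put $\tilde\g=\g\oplus\mathfrak z$, where $\mathfrak z$ consists of the linear functions of $\bw$, acting by
scalars. We use four known facts.

\smallskip\noindent
(N1) There is a surjection $U(\g)\to\End\rF(\bw)$ for which $\rF_\bv(\bw)$ has weight $\bw-\bv$. Moreover
$\rF(\bw)=\bigoplus\IC(\Mr(\bv,\bw))\otimes V(\bw-\bv)$, summed over dominant $\bw-\bv$, where $V(\cdot)$
denotes the simple module \cite[\S10]{N98}, \cite[\S15]{N01}.

\smallskip\noindent
(N2) Attracting sets in a generic deformation identify $\rF(\bw^1)\boxtimes\rF(\bw^2)$ with the hyperbolic
restriction of $\rF(\bw^1+\bw^2)$ \cite[\S5.4]{N16}. The standard polarization multiplies this isomorphism by
$(-1)^{b(y^1,y^2)}$. Here $y^j=(\bv^j,\bw^j)$, and $b$ is a bilinear form with
\[
b(y^1,y^2)+b(y^2,y^1)=(\bv^1,\bw^2)+(\bv^2,\bw^1)-(\bv^1,\bv^2).
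\]
The result is the stable envelope. It is associative and $\g$-linear, and its $\R$-matrix tends to $1$ at
infinity \cite[Chapters 4 and 5]{MO}.

\smallskip\noindent
(N3) Near a point of $\Mr(\bv,\bw)$, the variety $\M_0(\bw)$ is the product of this stratum and
$\M_0(\bw-\bv)$, equivariantly for any torus of $G_W$ fixing the point. The new framing at $i$ is the middle
cohomology of $V_i\to W_i\oplus\bigoplus_{c_{ij}=-1}V_j\to V_i$ \cite[\S3.3]{N01}.

\smallskip\noindent
(N4) Work over $\C(\hbar)$, and let $F_i$ be the $\C^\times_\hbar$-equivariant cohomology of $\M(\varpi_i)$.
The algebra $\Y$ acts faithfully on the collection of all products
$F_{i_1}[u_1]\otimes\dots\otimes F_{i_m}[u_m]$. It is generated by the matrix coefficients, in an auxiliary
factor $F_i$, of
\[
\mathscr T(u)=\R_1(u-u_1)\cdots\R_m(u-u_m).
\]
Give the coefficient of $u^{-k-1}$ degree $k$. Then $\gr\Y=U(\tilde\g[u])$. An element of degree $k$ acts by a
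polynomial of degree at most $k$ in the $u_j$, whose part of degree $k$ is the action of its symbol on the
product of evaluation modules \cite[\S5.5]{MO}, \cite[\S4]{N25}.

\begin{lem}\label{additive}
Suppose that the elements $x(\bw)\in\End\rF(\bw)$ are additive, meaning that $x(\bw^1+\bw^2)$ restricts to
$x(\bw^1)\otimes1+1\otimes x(\bw^2)$ under {\rm(N2)}. Then they come from a unique element of $\tilde\g$.
\end{lem}

\begin{proof}
Let $G_\Gamma\supset T_\Gamma$ be the simply connected group of $\g$ and its maximal torus. By (N1),
$\bigoplus_\bw(\End\rF(\bw))^*e^\bw$ is a subalgebra of $\C[G_\Gamma\times T_\Gamma]$. Additivity says that $x$
is a derivation of it at the identity. Inverting the $e^\bw$ with $\bw$ in the root lattice gives the coordinate
ring of $(G_\Gamma\times T_\Gamma)/Z(G_\Gamma)$, a group with Lie algebra $\tilde\g$.
\end{proof}

\subsection{The involution $\sigma$}
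Let $a$ be an automorphism of $\Gamma$ with $a^2=1$. Put $c=-1$ if $a$ exchanges two adjacent vertices and
$c=1$ otherwise. Choose $\varepsilon$ with $\varepsilon(ah)=c\,\varepsilon(h)$. Let $\delta\in\{\pm1\}^I$ satisfy
$\delta_i\delta_j=-c$ for adjacent $i,j$. There are two such $\delta$, and both are $a$-invariant.

Give $V$ a nondegenerate form which pairs $V_i$ with $V_{ai}$ and satisfies $(y,y')=\delta_i(y',y)$ for
$y\in V_i$. Give $W$ such a form with signs $-\delta_i$. Writing $*$ for right adjoints, set
\[
(\sigma x)_h=c\,\varepsilon(h)^{(1+c)/2}x_{a\bar h}^*,\qquad
(\sigma p)_i=-q_{ai}^*,\qquad (\sigma q)_i=p_{ai}^* .
\]
This is the map $a\tau$ of \cite[\S3]{Li19}. It is a symplectic involution, and $\mu\circ\sigma=-\mu^*$.
We stratify $\fS_0(\bw)=\M_0(\bw)^\sigma$ by the connected components of the $\Mr(\bv,\bw)^\sigma$.
These strata are symplectic and finite in number.

A vertex fixed by $a$ is \emph{orthogonal} if $\delta_i=1$ and \emph{symplectic} if $\delta_i=-1$.
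The isometry group $G_V^\sigma$ has a factor $\mathrm O(V_i)$ or $\mathrm{Sp}(V_i)$ at such a vertex, and a
factor $\mathrm{GL}(V_i)$ for each $a$-orbit with two elements.

\begin{Def}\label{datum}
A \emph{datum} consists of $a$, $\delta$, and a sign $s_i$ for each fixed vertex $i$.
A framing $\bw$ is \emph{admissible} if $a\bw=\bw$, if $\bw_i$ is even at orthogonal vertices, and if at a
symplectic vertex $\bw_i$ is odd exactly when $s_i=1$.

For $\bv\in(1+a)\mathbb N^I$, let $T$ be a maximal torus of $G_V^\sigma$ and $\Sigma=N(T)/T$.
Let $\eta$ be the character of $\Sigma$ which is the sign on the Weyl group of the identity component, and
which at an orthogonal vertex $i$ takes the value $-s_i$ on the change of sign of one coordinate.
\end{Def}

\section{Springer sheaves on $\sigma$-quiver varieties}

\subsection{A family of symplectic orbifolds}
Let $M$ be a symplectic representation of a reductive group $G$. We have in mind
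$(\bM(V,W)^\sigma,G_V^\sigma)$, $(\bM(V,W),G_V)$ and their products. Let $T$ be a maximal torus, $\ft=\Lie T$,
$\Sigma=N(T)/T$, and let $\mathcal B$ be the flag variety. Let $\ft^\circ$ be the set of regular elements of $\ft$
that are not orthogonal to $\Lie T_x$ for any stabilizer $T_x$, $x\in M$, of positive dimension.
Choose a dominant integral $\chi\in\ft^\circ$ and put
\[
Z=\{(x,\mathfrak b)\in M\times\mathcal B\mid\mu(x)\in\mathfrak b\},\qquad \X=Z^{\chi\text{-}ss}/G^0 .
\]
There is a natural map $\X\to\ft$, with fiber $X$ over $0$, and a projective map $\pi:\X\to M\git G$. Set
\[
\cG=\pi_*\C_\X[\dim\X],\qquad \Spr=\pi_*\C_X[\dim X].
\]
The image of $\X$ in $(M\git G)\times\ft$ is finite over $M\git G$. We use it as the base whenever we restrict
to a subvariety of $\ft$.

\begin{lem}\label{small}
$\X\to\ft$ is a smooth family of symplectic orbifolds, and $\pi$ is semismall on each fiber.
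Over $\ft^\circ$ the family is $\mu^{-1}(\ft^\circ)/T$, and $\cG$ is the intermediate extension of its
restriction to this locus. Hence $\Spr$ is a semisimple perverse sheaf with a $\Sigma$-action, independent
of $\chi$.
\end{lem}

\begin{proof}
The stabilizer of a closed semistable orbit is reductive and lies in a Borel subgroup. Its identity component
is thus conjugate to some $T_x^0$, on which $\chi$ must vanish. Since $\chi\in\ft^\circ$, it is trivial.
So all semistable points are stable, and $\X$ is a smooth family of Hamiltonian reductions.

Over $\ft^\circ$ we have $Z=G^0\times_T\mu^{-1}(\ft^\circ)$. As $\mu(x)$ is orthogonal to $\Lie T_x$, all
stabilizers here are finite. So all orbits are closed and stable, and $\pi$ is finite over $\ft^\circ$.

The direct image from any fiber is a nearby cycle sheaf along a line meeting $\ft^\circ$, and is therefore
perverse. This is semismallness. It follows that the part of $\X\times_{M\git G}\X$ over
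$\ft\smallsetminus\ft^\circ$ has dimension less than $\dim\X$, which gives the claim on $\cG$.
The action of $\Sigma$ on $\mu^{-1}(\ft^\circ)/T$ then extends to $\cG$ and restricts to $\Spr$.
\end{proof}

Let $\eta$ be a character of $\Sigma$ that restricts to the sign on the Weyl group of $G^0$, and let
$\Spr^\eta$ be the $\eta$-isotypic summand.

\begin{lem}\label{support}
The sheaf $\Spr^\eta$ is supported on $\mu^{-1}(0)\git G$. For $(\bM(V,W),G_V)$ it is $\rF_\bv(\bw)$.
\end{lem}

\begin{proof}
Recall that the $*$- and $!$-restrictions to the nilpotent cone of the sign summand of the
Grothendieck--Springer sheaf are supported at $0$.

Let $\mathcal Q$ be the $G^0$-equivariant direct image to $M\git G$ of the dualizing complex of $Z$, shifted so
that it agrees with $\cG$ over $\ft^\circ$. By base change it is the direct image of $\mu^!$ of the
Grothendieck--Springer sheaf, so it has a sign summand. Restriction to $Z^{\chi\text{-}ss}$ gives a map
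$\mathcal Q\to\cG$. The closure in $\X\times_{M\git G}Z$ of the graph of the quotient map over $\ft^\circ$ is an
equivariant Borel--Moore cycle. Since $\X$ is rationally smooth and $\pi$ is proper, it defines a map
$\cG\to\mathcal Q$ (compare the nonabelian stable envelope of \cite{AO}).

Both maps are the identity over $\ft^\circ$. By Lemma~\ref{small}, the sign summand of $\cG$ is therefore a
retract of that of $\mathcal Q$. Let $y\in M\git G$ lie over $0\in\ft$ and outside $\mu^{-1}(0)\git G$. On the
preimage of $y$ in $M$, the map $\mu$ takes nonzero nilpotent values. So the sign summand of $\mathcal Q$ has
zero costalk at $y$. The first claim follows by Verdier duality.

For the second, take $\chi$ close to the ray of $\xi$. Then $\X$ is the pullback of the Grothendieck--Springer
map along the smooth map $\bM(V,W)^{\xi\text{-}ss}/G_V\to[\Lie G_V/G_V]$. The claim follows from the first
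sentence of the proof.
\end{proof}

\subsection{The sheaf $\rP(\bw)$}
Fix a datum and an admissible $\bw$. Apply the above to $(\bM(V,W)^\sigma,G_V^\sigma)$ and the character $\eta$
of Definition~\ref{datum}. The map $\mu^{-1}(0)^\sigma\git G_V^\sigma\to\fS_0(\bw)$ is finite by Luna's
theorem~\cite{L75}. Let $\rP_\bv(\bw)$ be the direct image of $\Spr^\eta$, and put
\[
\rP(\bw)=\bigoplus_{\bv\in(1+a)\mathbb N^I}\rP_\bv(\bw).
\]
We shall see in Proposition~\ref{finite} that the sum is finite. The summand $\rP_0(\bw)$ is the skyscraper
sheaf $\C_0$ at the origin.

Take the disjoint union over $\bv$ of the parts of $X$ lying over $\mu^{-1}(0)^\sigma\git G_V^\sigma$, and let
$\fY(\bw)$ be its fiber square over $\fS_0(\bw)$. By semismallness and \cite[\S\S8.6, 8.9]{CG},
$\End\rP(\bw)=e\,\rH_{top}(\fY(\bw))\,e$, where $e$ is the projector attached to $\eta$.

\begin{lem}\label{hbar}
{\rm(1)} $\rP_\bv(\bw)$ is constructible with respect to the strata of $\fS_0(\bw)$.

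{\rm(2)} If $S$ is a stratum of $\fS_0(\bw^0)\times\prod_j\M_0(\bw^j)$, then $\hbar\neq0$ in
$\rH^2_{\C^\times_\hbar}(S)$. Consequently $\hbar:\Hom\to\Ext^2_{\C^\times_\hbar}$ is injective on equivariant
semisimple perverse sheaves constructible with respect to these strata.
\end{lem}

\begin{proof}
A $\sigma$-invariant function on $\M_0(\bw)$ lifts to a function on $\bM(V,W)$ invariant under $G_V$ and
$\sigma$. Its Hamiltonian vector field is tangent to $\bM(V,W)^\sigma$ and preserves $\mu$, so it lifts to $X$.
These fields span the tangent spaces of the strata, and $\pi$ is proper. This proves (1).

In (2) we may assume $\dim S>0$. The closure of $S$ is a cone with positive weights, in which the boundary of
$S$ has codimension at least two. So $S/\C^\times_\hbar$ contains a complete curve, and $\hbar$ has nonzero
degree on it. If $\hbar$ killed a nonzero morphism, it would kill the identity of a simple summand
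$\IC(S,\mathcal L)$. Restricting to $S$ and taking the trace gives a contradiction.
\end{proof}

\subsection{Hyperbolic restriction}\label{hyp}
Let $A$ be a torus, and let $\bT=A\times\C^\times_\hbar$ act on an affine variety $Y$. A cocharacter $\lambda$ of
$A$ has a fixed locus $Y^\lambda$ and an attracting set $\iota:Y^+\to Y$. Put $\Phi_\lambda=\lim_!\iota^*$, where
$\lim:Y^+\to Y^\lambda$. There is a natural map $\Phi_\lambda\mathcal F\to\mathcal F|_{Y^\lambda}$. Its cone is
killed by a product of weights of coordinate functions that cut out $Y^\lambda$ in $Y^+$. After inverting such
weights we obtain an isomorphism, natural in the equivariant complex $\mathcal F$,
\[
R:\Phi_\lambda\mathcal F\longrightarrow\Phi_{-\lambda}\mathcal F .
\]
Let $A=\C^\times$, with equivariant parameter $u$. If both sides are perverse, then $R=\sum_{k\geq0}R_ku^{-k}$
with $R_k\in\Ext^{2k}_{\C^\times_\hbar}$.

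Now let $A$ act linearly and symplectically on $M$, commuting with $G$. Define $\cG^\lambda$ and $\Spr^\lambda$
from the fixed loci $\X^\lambda$ and $X^\lambda$, shifting each component by its own dimension.

\begin{prop}\label{rank1}
\begin{enumerate}
\item There are canonical isomorphisms $\Spr^\lambda\cong\Phi_{\pm\lambda}\Spr$. They commute with $\Sigma$ and
with iterated hyperbolic restriction. We use them to regard $R$ as an operator on $\Spr^\lambda$.
\item $R_0$ acts by $(-1)^n$ on a component of codimension $2n$, and $R_1\in\hbar\End\Spr^\lambda$.
\item The diagonal block of $R_0^{-1}R_1$ at a component with attracting weights $m_1,\dots,m_n$ is
$\hbar\sum_j m_j^{-1}$.
\item $R$ is symmetric with respect to Poincar\'e duality.
\end{enumerate}
The same holds with $X$ replaced by the fixed locus of a torus commuting with $\lambda$.
\end{prop}

\begin{proof}
(1) The proof of Lemma~\ref{small} shows that $\cG^\lambda$ is an intermediate extension from $\ft^\circ$.
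The attracting and repelling normal bundles $N^\pm$ of $\X^\lambda$ are paired by the symplectic form, so they
have equal ranks. The Bia\l ynicki-Birula decomposition therefore filters $\Phi_\lambda\cG$ with associated
graded $\cG^\lambda$. Thus $\Phi_\lambda\cG$ is an intermediate extension too. Over $\ft^\circ$ the map $\pi$ is
finite, so the attracting sets are closed and disjoint, and the filtration splits canonically. Extend this
splitting and restrict it to $0\in\ft$. The compatibilities hold because they hold over $\ft^\circ$.

(2) Over $\ft^\circ$ the operator $R$ is multiplication by $e(N^+)/e(N^-)$. If $N^+$ has Chern roots
$y_j+m_ju$, then
\begin{equation}\label{euler}
\frac{e(N^+)}{e(N^-)}=\prod_j\frac{y_j+m_ju}{\hbar-y_j-m_ju}
=(-1)^n\Big(1+\frac\hbar u\sum_j\frac1{m_j}+O(u^{-2})\Big).
\end{equation}
This is exactly $(-1)^n$ once we forget the action of $\C^\times_\hbar$. Taking nearby cycles along a line shows
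that the same is true of $R$ over $0$. The Gysin sequence
$\Hom\xrightarrow{\hbar}\Ext^2_{\C^\times_\hbar}\to\Ext^2$ now gives the claim.

(3) Let $S_\pm$ be the composite of $\Spr^\lambda\cong\Phi_{\pm\lambda}\Spr$ with restriction to $X^\lambda$, so
that $R=S_-^{-1}S_+$. By construction $S_\pm$ is triangular with diagonal $e(N^\pm)$. An entry whose target has
codimension $2n$ has degree $2n$. Its coefficient of $u^n$ comes from an endomorphism of the perverse sheaf
$\cG^\lambda$, so it is determined over $\ft^\circ$, where it vanishes off the diagonal. Hence
$S_\pm=e(N^\pm)(1+O(u^{-1}))$, with error term zero on the diagonal. Now use \eqref{euler}.

(4) Braden's theorem~\cite{B03} identifies the Verdier dual of $\Phi_\lambda\cG$ with $\Phi_{-\lambda}\cG$.
The two isomorphisms in (1) are then inverse transposes, as one checks over $\ft^\circ$. Let $i$ be the inclusion
of the fixed locus, and let $S'_\pm:\Spr^\lambda\to i^*\Spr$ be the two natural maps. It follows that
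$S'_+(S'_-)^t$ is the canonical map $i^!\Spr\to i^*\Spr$, which is its own transpose.
So $S'_+(S'_-)^t=S'_-(S'_+)^t$, and $R=(S'_-)^{-1}S'_+$ is symmetric.
\end{proof}

\section{$\K$-matrices}

\subsection{Restriction of $\rP(\bw)$}
Let $\bw=\bw^0+(1+a)(\bw^1+\dots+\bw^m)$ with $\bw^0$ admissible. Write
$W=W^0\oplus\bigoplus_j(W^j\oplus W^{-j})$, where $W^{j}$ and $W^{-j}$ are isotropic, dual to each other, and of
dimensions $\bw^j$ and $a\bw^j$. Let $A=(\C^\times)^m$ act on $W^{\pm j}$ with weight $\pm u_j$.
The ring of functions on $\M_0(\bw)$ is generated by the entries of the products $q\,x\cdots x\,p$.
Hence the walls in $\Lie A$ are $u_j=0$ and $u_i\pm u_j=0$, and the fixed locus in $\fS_0(\bw)$ is
$\fS_0(\bw^0)\times\prod_j\M_0(\bw^j)$. Call $0<u_1<\dots<u_m$ the standard chamber, and write $\Phi$ for its
hyperbolic restriction.

\begin{prop}\label{factor}
There are isomorphisms
\[
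\Phi\,\rP(\bw^0+(1+a)\bw^1)\cong\rP(\bw^0)\boxtimes\rF(\bw^1)
\]
which match $\rP_\bv$ with the sum of the $\rP_{\bv^0}\boxtimes\rF_{\bv^1}$ over $\bv=\bv^0+(1+a)\bv^1$.
They are associative with respect to the stable envelopes {\rm(N2)}.
\end{prop}

\begin{proof}
A point of $\mu^{-1}(\ft^\circ)/T$ is fixed by $\lambda$ exactly when a representative is fixed by
$\lambda\gamma$ for some rational cocharacter $\gamma$ of $T$, which is then unique. Let $V^k$ be the weight
spaces of $\gamma$. If $k\neq0,\pm1$, then scaling $V^k$ and $V^{-k}$ inversely fixes the representative, so
$V^k=0$. The pair $(M,G)$ cut out by $\gamma$ is thus
\[
\big(\bM(V^0,W^0)^\sigma\times\bM(V^1,W^1),\ G^\sigma_{V^0}\times G_{V^1}\big),
\]
and $\eta$ restricts to $\eta\boxtimes\mathrm{sgn}$ on the stabilizer of $\gamma$. Project to one $\gamma$ in
each $\Sigma$-orbit. Proposition~\ref{rank1}(1) and Lemma~\ref{support} then give an isomorphism of the required
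form. It remains to normalize it.

The same procedure for $(\bM(V,W),G_V)$, with the coordinates of $V^1$ listed before those of $V^2$, gives an
associative system of isomorphisms $\Phi\,\rF(\bw^1+\bw^2)\cong\rF(\bw^1)\boxtimes\rF(\bw^2)$.
Compare it with the unpolarized isomorphism of (N2) over the line $\C\xi\subset\ft$. Both are determined away
from $0$. There, in the model used at the end of Lemma~\ref{support}, the first is the second composed with the
smooth pullback of the parabolic restriction isomorphism for the sign summand of the Grothendieck--Springer
sheaf. So they differ by a scalar $\prod_i c'(\bv^1_i,\bv^2_i)$, where $c'$ depends only on the Springer theory
of $\mathrm{GL}_n$. By associativity $c'$ is a $2$-cocycle on $\mathbb N$, hence a coboundary. We remove it by
rescaling the identifications $\Spr^{\mathrm{sgn}}\cong\rF_\bv(\bw)$.

Let $I_+$ contain one vertex from each $a$-orbit with two elements. Choose $\gamma$ so that the coordinates of
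$\ft$ come in the order $(V^0_i,V^1_i)$ at a fixed vertex and $(V^0_i,V^1_i,(V^1_{ai})^*)$ at $i\in I_+$.
For $m=2$ the two ways of restricting then differ by exchanging the blocks $(V^1_{ai})^*$ and $V^2_i$.
So associativity with respect to (N2) holds up to the sign $(-1)^{\beta(y^1,y^2)}$, where
\[
\beta(y^1,y^2)=b(y^1,y^2)+\sum_{i\in I_+}\bv^1_{ai}\bv^2_i
\]
is a bilinear form on $L=\mathbb Z^I\times\mathbb Z^I$.

The symmetric form $\beta+\beta^t$ is $a$-invariant, so it takes even values on $\ker(1+a)=(1-a)L$.
This sublattice therefore spans a commutative subalgebra of the group algebra of $L$ twisted by $(-1)^\beta$.
Induce a character of this subalgebra. The result is a right module with a basis indexed by $(1+a)L$, and its
structure constants $f(y^0,y^1)\in\C^\times$ satisfy
\[
f(y^0,y^1)\,f(y^0+(1+a)y^1,y^2)=(-1)^{\beta(y^1,y^2)}f(y^0,y^1+y^2).
\]
The pairs $y^0=(\bv^0,\bw^0)$ that occur lie in one coset of $(1+a)L$, which we identify with $(1+a)L$.
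Multiplying our isomorphisms by $f$ removes the sign.
\end{proof}

The last paragraph is the reason no hypothesis on polarizations is needed. We write
$\Delta:\End\rP(\bw)\to\End\rP(\bw^0)\otimes\End\rF(\bw^1)$ for the homomorphism induced by $\Phi$.

\subsection{The reflection equation}
For chambers $C$ and $C'$, the maps to the fixed locus give an isomorphism
$R_{C',C}:\Phi_C\rP(\bw)\to\Phi_{C'}\rP(\bw)$ after inverting the linear forms that are nonzero on $\Lie A$.
These forms are not zero divisors, since $\Ext_\bT=\Ext_{\C^\times_\hbar}\otimes\C[\Lie A]$ for perverse sheaves
on the fixed locus. Clearly $R_{C'',C'}R_{C',C}=R_{C'',C}$. By the leading term we mean the component in
$\Ext^0_{\C^\times_\hbar}$.

\begin{lem}\label{walls}
The leading terms of the $R_{C',C}$ are constant isomorphisms. Use them to identify all the $\Phi_C\rP(\bw)$.
\begin{enumerate}
\item Crossing a wall from $\alpha>0$ to $\alpha<0$ is given by an operator
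$1+\hbar r_\alpha/\alpha+O(\alpha^{-2})$. It is a function of $\alpha$ alone and is independent of the facet
crossed. The endomorphism $r_\alpha$ is unique.
\item Let $A'\subset A$ be a subtorus cut out by walls. The operator of a wall of $A'$ becomes, under hyperbolic
restriction, the ordered product of the operators of the walls of $A$ that restrict to it.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $C$ and $C'$ share a facet in the wall $\alpha=0$, and let $\lambda$ lie in this facet.
Then $R_{C',C}$ is the operator $R$ of \S\ref{hyp} for the perverse sheaf $\Phi_\lambda\rP(\bw)$ and the torus
$A/(\ker\alpha)^0$. Proposition~\ref{rank1} and Lemma~\ref{hbar} give the first claim, and all of (1) except
independence of the facet.

Next let $\lambda,\lambda'$ be generic cocharacters of $A'$. Let $C,C'$ contain $N\lambda+\lambda_1$ and
$N\lambda'+\lambda_1$ for $N\gg0$. By transitivity, $R_{C',C}$ is obtained by applying $\Phi_{\lambda_1}$ to the
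isomorphism $\Phi_\lambda\rP(\bw)\to\Phi_{\lambda'}\rP(\bw)$. Restricting this equality to $\Lie A'$ shows that
the leading terms correspond, and proves (2).

Finally take $A'=(\ker\alpha)^0$. The identifications on both sides of the wall are then induced by a single
isomorphism of perverse sheaves $\Phi_\lambda\rP(\bw)\cong\Phi_{\lambda'}\rP(\bw)$. Naturality of $R$ gives
independence of the facet.
\end{proof}

We regard these operators as acting on $\rP(\bw^0)\boxtimes\rF(\bw^1)\boxtimes\dots\boxtimes\rF(\bw^m)$ and write
\[
\K_j=1+\frac{\hbar\kappa_j}{u_j}+\cdots,\qquad
\R_{ij}=1+\frac{\hbar r_{ij}}{u_j-u_i}+\cdots,\qquad
\bar\R_{ij}=1+\frac{\hbar\bar r_{ij}}{u_i+u_j}+\cdots .
\]
By Proposition~\ref{factor} and (N2), the chambers in which all $u_j>0$ are identified with one another by
permuting the factors. So $\R_{ij}$ is the Maulik--Okounkov $\R$-matrix. Likewise $\K_j$ is the operator $\K$ of
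the case $m=1$ acting on the factors $0,j$, and $\bar\R_{ij}=\bar\R_{ji}$ is the operator of the case $m=2$ acting
on the factors $0,i,j$.

For $m=1$, the chamber $u_1<0$ becomes standard when $W^1$ and $W^{-1}$ are exchanged. So $R_0$ gives an
isomorphism $\rP(\bw^0)\boxtimes\rF(\bw^1)\to\rP(\bw^0)\boxtimes\rF(a\bw^1)$. On
$\rP_{\bv^0}\boxtimes\rF_{\bv^1}$ it is a scalar multiple of the isomorphism induced by $\sigma$ on the second
factor, by Proposition~\ref{rank1}(2) and the proof of Proposition~\ref{factor}. Thus for fixed
$y^0=(\bv^0,\bw^0)$ it has the form $1\boxtimes J$, where
\[
J:\rF(\bw^1)\xrightarrow{\ \sim\ }\rF(a\bw^1),\qquad J\,\rF_{\bv^1}(\bw^1)=\rF_{a\bv^1}(a\bw^1).
\]

\begin{prop}\label{RE}
We have $\bar\R_{12}=J_1^{-1}\R_{12}(u_1+u_2)J_1$. This operator on $\rF(\bw^1)\boxtimes\rF(\bw^2)$ is the same
for all $y^0$ with $\rP_{\bv^0}(\bw^0)\neq0$, and
\[
\K_1(u_1)\bar\R_{12}(u_1+u_2)\K_2(u_2)\R_{12}(u_2-u_1)
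=\R_{12}(u_2-u_1)\K_2(u_2)\bar\R_{12}(u_1+u_2)\K_1(u_1).
\]
\end{prop}

\begin{proof}
For the formula, cross the wall $u_1+u_2=0$ from the chamber $0<-u_1<u_2$, which is standard after exchanging
$W^{\pm1}$. Next apply Lemma~\ref{walls}(2) to the subtorus $u_1=0$ for $m=3$. It shows that $\bar\R$ is the same
for $y^0$ and $y^0+(1+a)y^1$ whenever $\rF_{\bv^1}(\bw^1)\neq0$. Any two values of $y^0$ can be brought to a
common value in this way, by taking $\bw^1$ large. Finally, the two sides of the reflection equation are the two
paths from the standard chamber to its opposite.
\end{proof}

We record three properties of the first-order term $\kappa$ of $\K$. It commutes with the image of $\Delta$, by
naturality. By Lemma~\ref{walls}(2) for $m=2$, the operators $\kappa$ of the subtori $u_1=u_2$ and $u_1=0$
restrict respectively to
\begin{equation}\label{fusion}
\kappa_1+\kappa_2+\tfrac12\bar r_{12}\qquad\text{and}\qquad\kappa_2+r_{12}+\bar r_{12}.
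\end{equation}
Lastly, along the fixed locus with $\gamma=0$ the attracting bundle is $\bigoplus_i\Hom(W^{-1}_i,V_i)$, of weight
one. Proposition~\ref{rank1}(3) gives:
\begin{equation}\label{vacuum}
\text{the diagonal block of $\kappa$ on $\rP_{\bv^0}(\bw^0)\boxtimes\rF_0(\bw^1)$ is the scalar }(\bv^0,\bw^1).
\end{equation}

\subsection{Finiteness}

\begin{prop}\label{finite}
For each admissible $\bw^0$, only finitely many $\rP_\bv(\bw^0)$ are nonzero.
\end{prop}

\begin{proof}
Take $m=1$ and $\bw^1=\rho$. We show that the eigenvalues of $\kappa$ on the $\Phi\,\rP_\bv(\bw)$ lie in a finite
set independent of $\bv$, and that $\kappa$ is self-adjoint.

Let $\IC(S,\mathcal L)$ be a simple summand of some $\rP_\bv(\bw)$. By semismallness $\mathcal L$ has finite
monodromy. Also by semismallness, the components of $\operatorname{Spec}\C[X]$ are conical symplectic
singularities. The direct image of $\C_X$ is constructible along their leaves, so $\bar S$ is the image of the
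closure of a leaf $S'$ under a finite map. The normalization of this closure is again a conical symplectic
singularity \cite{K06}. Hence $S'$ has finite algebraic fundamental group \cite{Na17}. The preimage of $S$ in
$S'$ has complement of codimension at least two, and it dominates $S$. So $S$ has finite algebraic fundamental
group as well. Thus only finitely many $\IC(S,\mathcal L)$ occur as $\bv$ varies. Since $\kappa$ is natural in the
sheaf, it has finitely many eigenvalues.

Consider a projective semismall map from a rationally smooth variety of dimension $d$. The intersection form on
the top homology of the fiber over a relevant stratum $S$ is definite, of sign $(-1)^{(d-\dim S)/2}$; see
\cite{dCM} and \cite[Th\'eor\`eme 5.3.1]{Sa88}. Apply this to the components of $X^\lambda$. By
Proposition~\ref{rank1}(2), the Poincar\'e pairing twisted by $R_0$ is definite on each multiplicity space of
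$\Spr^\lambda$. This pairing is $\Sigma$-invariant, and distinct components are orthogonal. The operator $\kappa$
is defined over $\mathbb R$ before the rescalings of Proposition~\ref{factor}, and it is self-adjoint by
Proposition~\ref{rank1}(4). The rescalings affect neither eigenvalues nor diagonal blocks.

So the norm of $\kappa$ is bounded independently of $\bv$. By \eqref{vacuum}, this norm is at least
$(\bv,\rho)=\sum_i\bv_i$ when $\rP_\bv(\bw^0)\neq0$.
\end{proof}

\section{$\sigma$-quiver varieties and symmetric pairs}

\subsection{The involution $\theta$}

\begin{lem}\label{theta}
We have $r_{12}=(\bw^1,\bw^2)-\Omega$. There is an automorphism $\theta$ of $\g$ with $\theta^2=1$ and
$\theta|_\fh=a$ such that $J^{-1}xJ=\theta(x)$ for $x\in\g$, and
\[
\bar r_{12}=(a\bw^1,\bw^2)-(\theta\otimes1)\Omega .
\]
\end{lem}

\begin{proof}
By Lemma~\ref{walls}(2) for $m=3$, both $r$ and $\bar r$ are additive in each argument. By
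Lemma~\ref{additive} they lie in $\tilde\g\otimes\tilde\g$. The operator $r$ commutes with $\g$ by naturality, so
it is a multiple of $\Omega$ plus a scalar. As in \eqref{vacuum}, its diagonal block at $\bv^2=0$ is
$(\bv^1,\bw^2)$. This determines both constants.

Proposition~\ref{RE} now gives $\bar r_{12}=(a\bw^1,\bw^2)-\sum J^{-1}x_kJ\otimes x^k$. Hence $x\mapsto J^{-1}xJ$
is a Lie algebra homomorphism $\g\to\tilde\g$, independent of $y^0$. It is nonzero and lands in
$[\tilde\g,\tilde\g]=\g$, so it is an automorphism $\theta$. Comparing weights gives $\theta|_\fh=a$.
Automorphisms are orthogonal, and $\theta$ is self-adjoint because $\bar r_{12}=\bar r_{21}$. So $\theta^2=1$.
\end{proof}

Let $\g=\fk\oplus\fp$ be the eigenspace decomposition of $\theta$. Then $\fh^a$ is a Cartan subalgebra of $\fk$,
and the positive roots of $\g$ determine positive roots of $\fk$, with half-sum $\rho_\fk$. We extend $\theta$ to
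$\tilde\g$ by letting it act on $\mathfrak z$ through $a$. Put
$C_\theta=\sum\theta(x_k)x^k=2C_\fk-C_\g$, where $C_\fk$ and $C_\g$ are the Casimir elements.

\subsection{The action of $\fk$}

\begin{thm}\label{action}
For each admissible $\bw^0$ there is a unique linear map $\varphi=\varphi_{\bw^0}:\g\to\End\rP(\bw^0)$ such that
\begin{equation}\label{kappa}
\kappa=\tfrac14\big((a\bw^1,\bw^1)-1\otimes C_\theta\big)-2\sum_k\varphi(x_k)\otimes x^k+z(\bw^1)\otimes1
\end{equation}
for all $\bw^1$, where $z(\bw^1)\in\End\rP(\bw^0)$ is linear in $\bw^1$. The map $\varphi$ vanishes on $\fp$ and
is a Lie algebra homomorphism on $\fk$. Moreover
\[
\Delta\varphi(x)=\varphi(x)\otimes1+1\otimes x\qquad(x\in\fk),
\]
and the kernels of the maps $U(\fk)\to\End\rP(\bw^0)$ have zero intersection.
\end{thm}

\begin{proof}
The coproduct of $C_\theta$ is $C_\theta\otimes1+1\otimes C_\theta+2(\theta\otimes1)\Omega$. By the first formula
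in \eqref{fusion}, the operator $\kappa-\frac14((a\bw^1,\bw^1)-C_\theta)$ is therefore additive in $\bw^1$.
Lemma~\ref{additive} gives \eqref{kappa}. Substitute this in the second formula in \eqref{fusion}, and compare
the coefficients of $x^k$ in the last factor. We get
\[
\Delta\varphi(y)=\varphi(y)\otimes1+1\otimes y_\fk,\qquad y_\fk=\tfrac12(y+\theta y),\quad y\in\g .
\]
This operator commutes with $\kappa$, and $y_\fk$ commutes with $C_\theta$. The component of the commutator in
$\End\rP(\bw^0)\otimes\g$ gives
\[
\sum_k[\varphi(y),\varphi(x_k)]\otimes x^k+\sum_k\varphi(x_k)\otimes[y_\fk,x^k]=0 .
\]
By invariance of $\Omega$, this says $[\varphi(y),\varphi(x)]=\varphi([y_\fk,x])$ for all $x,y\in\g$.
So $\varphi|_\fk$ is a homomorphism. Taking $y\in\fk$ and $x\in\fp$ and then exchanging them shows that
$\varphi$ vanishes on $[\fk,\fp]=\fp$.

Finally, the map $U(\fk)\to\End\rP(\bw^0)\otimes U(\g)$ given by $\Delta\varphi$ is injective, as one sees on
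leading terms in the second factor. By (N1), $U(\g)$ acts faithfully on the collection of all $\rF(\bw^1)$.
\end{proof}

\subsection{Weights}

\begin{prop}\label{weights}
The Cartan subalgebra $\fh^a$ acts on $\rP_\bv(\bw)$ by the weight
\[
\nu_\bv(\bw)=\tfrac12(\bw-\bv+\bd-\rho_\fk),\qquad \bd=\sum_{i\in I}\frac{2+\delta_ic_{i,ai}}4\,\varpi_i .
\]
\end{prop}

\begin{proof}
We first compute $z$. Take $\bw^1$ in the root lattice, and take $\bv^1=\bw^1$ as weights. Then $\g$ acts
trivially on the summand $\IC(\Mr(\bv^1,\bw^1))$ of $\rF(\bw^1)$. Let $S\subset\Mr(\bv^0,\bw^0)^\sigma$ be a
stratum. The product $S'=S\times\Mr(\bv^1,\bw^1)$ is open in the $A$-fixed locus of the symplectic manifold
$\tilde S=\Mr(\bv^0+(1+a)\bv^1,\bw)^\sigma$.

At a point of $S'$, the summands framed by $W^{\pm1}$ contribute nothing to the middle cohomology in (N3).
So $A$ acts trivially on the transversal slice. Hence the attracting and repelling sets of $S'$ lie in
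$\tilde S$, where they are affine bundles over $S'$. The cohomology sheaves of $\rP(\bw)$ are locally constant on
$\tilde S$. So the restriction of $R$ to $S'$ is multiplication by the class \eqref{euler} for the normal bundle
of $S'$ in $\tilde S$. By Lemma~\ref{hbar}(2), $\kappa$ acts on the summands with support $\overline{S'}$ by
$n_1+n_2/2$, where $n_j$ is the rank of the part of weight $j$ of this bundle.

We read off $n_j$ from the tangent complex $\Lie G_V\to\bM(V,W)\to\Lie G_V$. Its part of weight one consists of
two blocks exchanged by $\sigma$. Thus
\[
n_1=(\bv^0,\bw^1)+(\bv^1,\bw^0)-(\bv^0,\bv^1)=(\bw^0,\bw^1).
\]
The cohomology of its part of weight two has dimension $(a\bw^1,\bw^1)$. On this part, $\sigma$ has trace
$-\delta_i\bv^1_i$ on $\Hom(V_i^{-1},V_i^1)$ for a fixed vertex $i$. It has the same trace on the space of an
arrow from $ai$ to $i$, and it permutes all other summands freely. Therefore
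\[
n_2=\tfrac12\Big((a\bw^1,\bw^1)+\sum_i\delta_ic_{i,ai}\bv^1_i\Big).
\]
Neither number depends on $S$. Comparison with \eqref{kappa} shows that $z(\bw^1)$ is the scalar
$(\bw^0+\bd-\rho/2,\bw^1)$. By linearity this holds for all $\bw^1$.

Now $\rF_0(\bw^1)$ is a highest weight line for both $\g$ and $\fk$. So $C_\theta$ acts on it by
$(a\bw^1,\bw^1)+(4\rho_\fk-2\rho,\bw^1)$. Equations \eqref{vacuum} and \eqref{kappa} give, on $\rP_{\bv^0}(\bw^0)$,
\[
(\bv^0,\bw^1)=-2\varphi(\bw^1)+(\bw^0+\bd-\rho_\fk,\bw^1),
\]
where $\bw^1$ is regarded as an element of $\fh$. This is the claim.
\end{proof}

\subsection{Every symmetric pair occurs}

\begin{prop}\label{painting}
For a fixed vertex $i$, the involution $\theta$ acts on $\g_{\alpha_i}$ by $s_i$. Consequently every
automorphism of $\g$ with square $1$ is conjugate to the $\theta$ of some datum, for either choice of $\delta$.
\end{prop}

\begin{proof}
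Take $\bv=2\alpha_i$ and $\bw_i$ large. Then $M=\Hom(V_i,W_i)$, and $G$ is $\mathrm O_2$ or $\mathrm{Sp}_2$.
Stability means that the distinguished isotropic line of $V_i$ has nonzero image. So $X=T^*Q$, where $Q$ is the
variety of isotropic lines in $W_i$. The multiplicity space of $\C_0$ in $\Spr$ is the top cohomology of $Q$.
It is spanned by a power of the first Chern class of the tautological line. The nontrivial element of $\Sigma$
inverts this line bundle over $\ft^\circ$, so it acts on the multiplicity space by $(-1)^{\dim Q}$.
We have $\dim Q=\bw_i-1$ at an orthogonal vertex and $\dim Q=\bw_i-2$ at a symplectic one.
By Definition~\ref{datum}, $\C_0$ occurs in $\rP_{2\alpha_i}(\bw)$ if and only if $s_i=1$.

Suppose that $\g_{\pm\alpha_i}\subset\fk$. Since $(\nu_0(\bw),\alpha_i)>0$, the map
$\varphi(\g_{-\alpha_i})$ is nonzero on $\rP_0(\bw)=\C_0$. So $\C_0$ occurs in $\rP_{2\alpha_i}(\bw)$.

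Suppose that $\g_{\pm\alpha_i}\subset\fp$, and write $\bw=\bw^0+2\varpi_i$. Then
\[
\Phi\,\rP_{2\alpha_i}(\bw)=\big(\rP_{2\alpha_i}(\bw^0)\boxtimes\rF_0(\varpi_i)\big)
\oplus\big(\rP_0(\bw^0)\boxtimes\rF_{\alpha_i}(\varpi_i)\big),
\]
and $\kappa$ is block diagonal by \eqref{kappa}. It acts on the first block by $2$, by \eqref{vacuum}. On the
second it acts by $\bw^0_i$ plus a constant independent of $\bw^0$, by the formulas for $z$ and $\nu_0$.
So $\kappa$ is invertible. But $\kappa$ vanishes on $\Phi\,\C_0$. Hence $\C_0$ does not occur.

For the last claim, every involution preserves some Borel subalgebra and a Cartan subalgebra in it. It is
determined, up to conjugation by the maximal torus, by the induced diagram involution and its signs at the fixed
vertices. These form its Vogan diagram; see \cite[Chapter VI]{Kn}.
\end{proof}

This completes the proof of Theorem~\ref{B}. To obtain a $\K$-matrix on the cohomology of Nakajima varieties
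alone, we need the factor $\rP(\bw^0)$ to be trivial.

\begin{prop}\label{minimal}
Every symmetric pair $(\g,\fk)$ comes from a datum that has an admissible framing $\wm$ with $\rP(\wm)=\C_0$.
\end{prop}

\begin{proof}
For $(\mathfrak{sl}_2,\mathfrak{so}_2)$ take $\delta=-1$ and $\wm=0$. Then $M=0$, so $X$ is empty for
$\bv\neq0$. We exclude this pair from now on. Choose a $\theta$-stable positive system of $\g$ that induces a
given positive system of $\fk$ and makes $\rho_\fk$ dominant. This fixes $a$ and the $s_i$.

\emph{Step 1. We may assume that no nonzero central element of $\fk$ is a nonnegative combination of simple roots.}
If $\fk$ has a center, then $a=1$ and $\fk$ is a Levi subalgebra. Its center is spanned by a weight $\omega$ that
takes the values $\pm1$ on the roots of $\fp$. Suppose that $\pm\omega$ is a nonnegative combination of simple
roots. Since $(\omega,\rho_\fk)=0$, only simple roots orthogonal to $\rho_\fk$ occur. These lie in $\fp$. No two of
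them are adjacent, for their sum would be a root of $\fk$ orthogonal to $\rho_\fk$. At least two of them occur,
since $\alpha_i/2$ is not a weight. Reflect the positive system in one that occurs. This keeps the positive roots
of $\fk$, keeps $\rho_\fk$ dominant, and gives $\omega$ coefficients of both signs.

\emph{Step 2. For one choice of $\delta$ there is an admissible $\bw$ with $\nu_0(\bw)$ central in $\fk$.}
Let $\Lambda$ be the weight lattice of $\g$ and $\bar\Lambda=\frac12(1+a)\Lambda$. If we allow $\bw$ to have
negative entries, the weights $\nu_0(\bw)$ fill a coset $\Lambda_\delta$ of $\bar\Lambda$. This coset consists of
integral weights of $\fk$, by Proposition~\ref{finite}. By Definition~\ref{datum} and the formula for $\bd$, the
cosets $\Lambda_\delta$ and $\Lambda_{-\delta}$ differ by
\[
\tfrac12\sum_{s_i=-1}\varpi_i\quad\text{if }c=1,\qquad
\tfrac14(\varpi_j+\varpi_{aj})\quad\text{if $c=-1$, where $j$ is adjacent to $aj$}.
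\]
Suppose that $\fk$ is semisimple. The index of $\bar\Lambda$ in the weight lattice of $\fk$ is the order of
$\pi_1(G_\Gamma^\theta)$, which is at most $2$ by the classification of symmetric pairs. So if the two cosets are
distinct, one of them contains $0$. They coincide only when $c=1$ and all $s_i=1$. In that case
$G_\Gamma^\theta$ is $G_\Gamma$, $\mathrm{Sp}_{2n}$, $\mathrm{Spin}_{2n-1}$ or $\mathrm F_4$, and the index is $1$.

Suppose that $\fk$ has a center. Its real integral weights form $\Lambda+\mathbb R\omega$, and the two cosets
differ by $\omega/2$. So one of them contains $\tau\omega$ with $|\tau|\leq1/4$.

In either case we obtain a central $\nu$ such that $\bw=\rho_\fk+2\nu-\bd$ is integral and has the required
parities. If $\fk$ is semisimple, then $\bw_i\geq-\bd_i$. Otherwise $\bw_i\geq-\bd_i-\frac12$ and
$\bd_i\in\{0,1\}$. Now $\bd_i\leq1$, with equality only at orthogonal vertices, where $\bw_i$ is even.
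Hence all $\bw_i\geq0$.

\emph{Step 3.} For this $\bw$, the multiplicity spaces of $\rP(\bw)$ are finite-dimensional $\fk$-modules with
weights of the form $\nu-\bv/2$, $\bv\geq0$. The average of a weight over the Weyl group of $\fk$ is central.
If some $\bv\neq0$ occurred, this would contradict Step~1. So $\wm=\bw$ has $\rP(\wm)=\rP_0(\wm)=\C_0$.
\end{proof}

\begin{example}
Let $c=1$ and let all $s_i=1$. Then $\wm=\rho_\fk-\bd$ is the sum of the $\varpi_i$ over the symplectic vertices.
For $(\mathfrak{sl}_{2n},\mathfrak{sp}_{2n})$ with orthogonal middle vertex, $\wm=0$.
For $(\mathfrak e_6,\mathfrak f_4)$ it is one of the two $a$-invariant fundamental weights.
\end{example}

\section{Twisted Yangians}

\subsection{The algebra $\Y_\sigma$}
Fix a symmetric pair and a datum as in Proposition~\ref{minimal}, and take $\bw^0=\wm$. The factor
$\rP(\bw^0)$ disappears. So $\K(u)$ is an operator on the equivariant cohomology of $\M(\bw^1)$, rational in $u$,
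and it satisfies the reflection equation of Proposition~\ref{RE}.

Take $m$ fundamental factors and an auxiliary one with parameter $u\gg u_m$. Moving $u$ from $+\infty$ to
$-\infty$ gives the operator
\begin{equation}\label{S}
\begin{split}
\mathscr S(u)&=\bar\R_m(u+u_m)\cdots\bar\R_1(u+u_1)\,\K(u)\,\R_1(u-u_1)\cdots\R_m(u-u_m)\\
&=J^{-1}\mathscr T(-u)^{-1}J\,\K(u)\,\mathscr T(u),
\end{split}
\end{equation}
where $J$ and $\K(u)$ act on the auxiliary factor. Following \cite[\S5.6]{Li19} and \cite{N25}, let
$\Y_\sigma\subset\Y$ be the subalgebra generated by the auxiliary matrix coefficients of the expansion of
$\mathscr S(u)$ in $u^{-1}$. Give it the filtration induced from $\Y$.

Every chamber of $A$ becomes standard after permuting the $W^j$ and exchanging some $W^j$ with $W^{-j}$. So every
chamber identifies the localization of $\rH_\bT^*(\rP(\bw))$ with one of the $\Y$-modules in (N4).

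\begin{thm}\label{main}
\begin{enumerate}
\item The coproduct of $\Y$ maps $\Y_\sigma$ into $\Y_\sigma\otimes\Y$.
\item $\gr\Y_\sigma=U(\tilde\g[u]^\theta)$.
\item An element of $\Y$ lies in $\Y_\sigma$ if and only if its action on every localized $\rH^*_\bT(\rP(\bw))$
is independent of the chamber. It then acts through the convolution algebra
$\Ext^*_\bT(\rP(\bw),\rP(\bw))\otimes\C(\hbar)$.
\end{enumerate}
\end{thm}

\begin{proof}
Split the $m$ factors into an inner and an outer group. By \eqref{S}, the coproduct of $\mathscr S(u)$ is
$J^{-1}\mathscr T_{out}(-u)^{-1}J\,\mathscr S_{in}(u)\,\mathscr T_{out}(u)$. This proves (1).

Let $\Y'$ be the subalgebra of elements whose action is independent of the chamber. By the proof of
Lemma~\ref{walls}(2), $\mathscr S(u)$ is, in each chamber, the hyperbolic restriction of one and the same
operator. This operator is the $\bT$-equivariant $\K$-matrix of $\rP(\bw)\boxtimes\rF(\varpi_i)$ for the
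auxiliary $\C^\times$. Its auxiliary matrix coefficients lie in the convolution algebra. This proves the last
sentence of (3) for elements of $\Y_\sigma$, and shows that $\Y_\sigma\subset\Y'$. It remains to prove
\[
U(\tilde\g[u]^\theta)\subset\gr\Y_\sigma\qquad\text{and}\qquad\gr\Y'\subset U(\tilde\g[u]^\theta).
\]

Write $\Theta(xu^k)=\theta(x)(-u)^k$. The coefficient of $u^{-k-1}$ in \eqref{S} has degree at most $k$. Up to a
constant when $k=0$, its symbol acts by
\[
\hbar\sum_j\big(r_j\,u_j^k+\bar r_j\,(-u_j)^k\big),
\]
where $r_j$ and $\bar r_j$ act on the $j$-th factor and the auxiliary one. By Lemma~\ref{theta}, $r$ is a
nondegenerate tensor in $\tilde\g\otimes\tilde\g$, and $\bar r=(\theta\otimes1)r$. Since $\tilde\g$ acts
faithfully on $\bigoplus_iF_i$, the matrix coefficients of these symbols give all $(1+\Theta)(xu^k)$ with
$x\in\tilde\g$. This is the first inclusion.

Let $y\in\Y'$ have symbol $\bar y$. The two chambers adjacent along $u_1=0$ are related by $J\K(u_1)$, acting on
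the first factor. So this operator intertwines the actions of $y$ on $F_{i_1}[u_1]\otimes\cdots$ and on
$F_{ai_1}[-u_1]\otimes\cdots$. Take the parts of top degree in the $u_j$. Since $\K(\infty)=1$ and
$J^{-1}xJ=\theta(x)$, the action of $\bar y$ on a product of evaluation modules is unchanged when the first factor
is twisted by $\Theta$. By cocommutativity the same holds for any factor, and so for any set of factors. These
products are jointly faithful, so the coproduct of $\bar y$ is fixed by $\Theta\otimes1$.

Symmetrization identifies the coalgebra $U(\tilde\g[u])$ with polynomial functions on the dual of $\tilde\g[u]$.
Our condition becomes $\bar y(\Theta\ell+\ell')=\bar y(\ell+\ell')$ for all $\ell,\ell'$. Thus $\bar y$ is
constant along the $(-1)$-eigenspace of $\Theta$, which means $\bar y\in U(\tilde\g[u]^\theta)$.
\end{proof}

This completes the proof of Theorem~\ref{A}.

\subsection{Poles of the $\K$-matrix}
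The geometry also locates the poles, uniformly in the symmetric pair. Let $\mathsf h$ be the Coxeter number
of $\g$.

\begin{prop}
For every $\bw^1$, the poles of $\K(u)$ on the $\C^\times_\hbar$-equivariant cohomology of $\M(\bw^1)$ lie in the
set $\{k\hbar/2,\ k\hbar/4\mid 2\leq k\leq\mathsf h\}$.
\end{prop}

\begin{proof}
Paths of length greater than $\mathsf h-2$ vanish in the preprojective algebra. By the moment map equation, the
functions on $\M_0(\bw)$ are therefore generated by the entries of products $q\,x\cdots x\,p$ with $k$ factors,
$2\leq k\leq\mathsf h$. Those that cut out the fixed locus inside the repelling set have weights
$\pm(k\hbar/2-u)$ or $\pm(k\hbar/2-2u)$. By \S\ref{hyp}, only these weights must be inverted to define $R$.
\end{proof}

\end{document}
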